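# Fully Dynamic $c$-Edge-Connectivity in Polylogarithmic Time via Tree Packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $c$, we give a deterministic fully dynamic algorithm that decides whether two query vertices are $c$-edge-connected, in polylogarithmic amortized time per operation. Such a bound was known only for $c\le 2$; for $c\ge3$ the best bound was $n^{o(1)}$. A variant of the construction maintains the global minimum cut value $\lambda$ in amortized time $\mathrm{poly}(k,\log n)$ whenever $\lambda\le k$, and hence a $(1+\varepsilon)$-approximation of $\lambda$ in polylogarithmic time.

## 1. Introduction

Let $G$ be an undirected $n$-vertex multigraph undergoing edge insertions and deletions. Let $\lambda(u,v)$ be the least number of edges whose removal separates $u$ from $v$. In *fully dynamic $c$-edge-connectivity*, a query names $u\neq v$ and asks whether $\lambda(u,v)\ge c$.

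**Previous results.**

- For $c\le2$, polylogarithmic amortized time has been known since the 1990s [HK, HLT]. Meierhans, Probst Gutenberg and Yeh [MPY] recently obtained a randomized polylogarithmic worst-case bound.
- For $c=3$, the bound stood at $O(n^{2/3})$ for over two decades [GI, EGIN].
- For every constant $c\ge3$, the best known algorithm is that of Jin and Sun [JS]. It takes deterministic worst-case time $n^{o(1)}$ for $c=(\log n)^{o(1)}$, and is superpolylogarithmic even for $c=3$.
- Polylogarithmic time for $c\ge 3$ was known offline, when all operations are given in advance [C+].

Throughout, $G$ starts with no edges, and $m$ is a strict upper bound on the number of vertices plus edges. For simple graphs, $\log m=O(\log n)$. Setting up the empty structures costs no more than $O(m)$ operations.

**Theorem 1.** *For every $c\ge2$ there is a deterministic data structure supporting insertions, deletions and queries in amortized time $2^{O(c^3)}\log^{c+12}m$. A query $(u,v)$ returns $\min\{\lambda(u,v),c\}$, together with a minimum $u$–$v$ cut if $\lambda(u,v)<c$.*

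This also extends the range of subpolynomial time to $c=o(\log^{1/3}n)$. Unlike the bound of [JS], ours is amortized.

A second application concerns the global edge connectivity $\lambda$. For $\lambda\le k$, de Vos and Christiansen [dVC] obtained update time $\tilde O(k^{5.5}\sqrt n)$, improving on Thorup [T]. Following [JST], El-Hayek, Henzinger and Li [EHL] obtained $n^{o(1)}$ time for $k\le 2^{O(\log^{3/4-\zeta}n)}$ with fixed $\zeta>0$, and also for $(1+\varepsilon)$-approximation. For unrestricted $\lambda$ in simple graphs, $\tilde O(n^{12/13})$ is known [KK].

**Theorem 2.** *The value $\min\{\lambda,k+1\}$ can be maintained deterministically in amortized time $O(k^{10}\log^7m)$. A $(1\pm\varepsilon)$-approximation of $\lambda$ can be maintained in amortized time $O(\varepsilon^{-20}\log^{18}m)$; each answer is correct with high probability against an oblivious adversary.*

**Ideas and credit.** Our starting point is the argument of de Vos and Christiansen [dVC]. They contract the edges of low load in a tree packing and count the remaining edges twice, once by ideal loads and once by degrees. They conclude that some minimum cut is either exposed by the packing or trivial in the contracted graph.

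A minimum $u$–$v$ cut need not be a global minimum cut, so their theorem does not apply to our problem. Their argument does. In Section 3 we remove edges of high load until every small cut is nearly trivial, and the double count bounds the number of removals per deletion. This replaces the expander decompositions of earlier work. We combine it with colourings in the style of [CCHPP], which were also paired with tree packings in [EHL].

Section 4 shrinks the set of relevant edges by a constant factor, using a well-linked splitting as in [C+]. Section 5 stacks $O(\log m)$ such levels. The obstacle there is that changes normally multiply from level to level. For $c\le2$, [MP, MPY] avoid this by letting a level simply forward the edges that lower levels pass up. For larger $c$, these edges can combine with others into new small cuts. Our observation is that an edge passed up *because of* another edge is needed only in cuts containing both. Such chains of causes have length at most $c$, however many levels there are.

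## 2. Tools

A *cut* is an edge set $\delta_G(S)$ with $S\subseteq V$. The symmetric difference of two cuts is a cut. An edge that is deleted and reinserted counts as a new edge.

**Dynamic forests.** A maximal spanning forest can be maintained deterministically in amortized time $O(\log^2m)$, with at most one replacement edge per deletion. A minimum spanning forest takes $O(\log^4m)$ [HLT]. Euler-tour trees [HK] and top trees [AHLT] support the usual tour, ancestor and path operations in $O(\log m)$ time.

**Colourings** [CCHPP, Lemma 1.1]. Given an $N$-element set and $a\ge b\ge1$, one can construct $2^{O(b\log(a+b))}\log N$ red/blue colourings, in $N$ times that much time, with this property. For any disjoint sets of sizes at most $a$ and $b$, some colouring makes the first blue and the second red.

**Greedy packings.** A *greedy packing* is a sequence of $\tau$ maximal spanning forests. Each has minimum weight, where the weight of an edge is the number of earlier forests containing it, and ties are broken by a fixed order. The *load* $\ell(e)$ is the fraction of the forests containing $e$.

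A greedy packing can be maintained with $O(\tau^2)$ minimum-spanning-forest updates per edge update [TK]. Indeed, by induction over the forests, inserting an edge never increases the weight of another edge. The total weight does not decrease, so at most $\tau$ weights change for each forest. Deletion is the reverse.

The *ideal loads* $\ell^*$ of a connected graph are defined recursively. Choose a partition into $p\ge2$ parts minimizing $\Phi=(\text{number of crossing edges})/(p-1)$. Give the crossing edges ideal load $1/\Phi$, and recurse on the parts. The value $\Phi$ never decreases along the recursion [T; dVC, §3.1]. Disconnected graphs are treated componentwise.

**Fact 3** [T]. *In a connected graph with $m$ edges and edge connectivity $\lambda$, a greedy packing with $\tau\ge6\lambda\log m/\eta^2$, where $\eta<2$, satisfies $|\ell(e)-\ell^*(e)|\le\eta/\lambda$ for all $e$.*

**Fact 4** (the count in [dVC, §2.1]). *Let $a>0$ and $E^*=\{e:\ell^*(e)\ge a\}$. Deleting $E^*$ increases the number of components by at least $a|E^*|$.*

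*Proof.* The set $E^*$ consists of the crossing edges of the recursive steps with $\Phi\le1/a$. These steps form an initial portion of the recursion. Such a step removes $\Phi(p-1)\le(p-1)/a$ edges and adds $p-1$ parts. ∎

## 3. Making small cuts nearly trivial

Fix an integer $q$. A node set is *large* if it has more than $q$ nodes, and *small* otherwise.

**Lemma 5.** *Let $H$ be a multigraph with $N\ge2$ nodes and maximum degree at most 3, and let $q\ge\kappa\ge2$. As edges of $H$ are declared deleted, one can deterministically maintain a growing set $D\subseteq E(H)$ containing the deleted edges, such that:*

*(a) Initially $|D|\le64\kappa N/q$, and the first $t$ deletions add $O(\kappa t)$ edges to $D$.*

*(b) If at most $\kappa$ edges of $H-D$ leave a node set $S$, then each of them has an end in a small component of $H-D-\delta_H(S)$.*

*The total time is $2^{O(\kappa\log q)}N\log^{11}N$.*

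*Proof.* Call $H-D$ *$s$-breakable* if some component can be partitioned into two large connected sets with at most $s$ edges between them.

Suppose that removing at most $s$ edges from a component $X$ leaves two large components $C_1,C_2$. Then $H-D$ is $s$-breakable: split $X$ into the component of $X-C_1$ containing $C_2$, and the rest. So (b) holds whenever $H-D$ is not $\kappa$-breakable. We first describe how to destroy $s$-breakability for a given $s$.

**The packings.** Take the colourings of $E(H)$ with $a=2sq$ and $b=s$. For a given colouring, call an edge of $H-D$ *thin* if it is red and both its ends lie in large components of the blue subgraph of $H-D$. Form a graph $J$ from $H-D$ by replacing every edge that is not thin with $4s$ parallel copies.

Let $r=\lceil\log_2(2N)\rceil$ and $\eta=1/(4sr)$. Every nontrivial component of $J$ has edge connectivity between $1$ and $12s$. By Fact 3, a greedy packing with $\tau=\mathrm{poly}(s)\log^3N>4s$ forests has $|\ell-\ell^*|\le\eta$. We maintain such a packing for every colouring.

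A forest uses at most one of a set of parallel copies, and always a least-used one. So each copy has load at most $1/(4s)+1/\tau<1/(2s)$. Hence every edge of load at least $1/(2s)$ is thin.

**If $H-D$ is $s$-breakable, some packing has an edge of load at least $1/s$.** Take a witnessing partition. Around each end of each crossing edge, choose a tree with $q$ edges inside that end's side. Some colouring makes these trees blue and the crossing edges red. The crossing edges are then thin, so they form a nonempty cut of $J$ with at most $s$ edges. Every forest meets this cut, which proves the claim.

**A round.** While some packing has an edge of load at least $1/s$, do the following in that packing. Put
$$a_j=1/s-2j\eta,\qquad E_j=\{e:\ell(e)\ge a_j\}\qquad(0\le j\le r).$$
Since $a_r=1/(2s)$, all these edges are thin, and $1\le|E_0|\le|E_r|<2^r$. So some $j<r$ has $|E_{j+1}|\le2|E_j|$. Add $Y=E_{j+1}$ to $D$.

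The set $E^*=\{e:\ell^*(e)\ge a_j-\eta\}$ satisfies $E_j\subseteq E^*\subseteq Y$. By Fact 4, removing $Y$ creates at least $|E_j|/(2s)\ge|Y|/(4s)$ additional components. The edges of $Y$ are thin, so all their ends remain in large components. Therefore
$$\text{a round increases the number of large components by at least }|Y|/(4s).\tag{1}$$

**Initialization.** Starting from $D=\emptyset$, perform rounds with $s=16\kappa$. There are never more than $N/q$ large components, so (1) gives $|D|\le64\kappa N/q$. The resulting graph $H_0=H-D$ is not $16\kappa$-breakable.

**Deletions.** From now on use $s=\kappa$. After each deletion, add the edge to $D$ and perform rounds for as long as possible. This maintains (b).

Suppose that after $t$ deletions these rounds have added $z$ edges. Let $\Delta$ be the net increase in the number of large components since $H_0$. A deletion lowers this number by at most one, so (1) gives
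$$\Delta\ge z/(4\kappa)-t.$$
Now count by degrees. If a component of $H_0$ contains two or more of the current large components, then more than $16\kappa$ edges of $H_0$ leave each of them, because $H_0$ is not $16\kappa$-breakable. All these edges have been removed. Hence
$$\Delta\le 2(z+t)/(16\kappa).$$
Together these give $z\le(8\kappa+1)t$, proving (a).

**Time.** For each colouring, an edge stops being thin at most once and is removed at most once. Changes of thinness are found by searching $O(q)$ blue edges from the ends of each removed edge. Thus each $J$ undergoes $O(sN)$ updates, each costing $\mathrm{poly}(s)\log^{10}N$. Keeping edges sorted by load lets us find each $Y$ within this bound. Multiplying by the number of colourings gives the stated time. ∎

## 4. One level

**Lemma 6.** *There is a number $Q=2^{O(c^2)}$ and a deterministic structure, called a level, with the following behaviour. At any time it can be built afresh on a set $R\subseteq E(G)$. It then follows the updates to $G$ and releases edges of $R$. On request, for an edge $f$ of $G$, it returns a set $\mathrm{near}(f)\subseteq R$ of at most $Q$ edges.*

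*(i) A build releases at most $|R|/4$ edges. The first $t$ updates after it release at most $Qt$ more.*

*(ii) Let $K$ be a cut of the current graph with $|K|\le c$, and let $P\subseteq K\subseteq P\cup R$. For each $f\in P$, fix a set $\mathrm{near}(f)$ returned at any time since the build. Then there is a cut $K'\supseteq P$ with $|K'|\le|K|$ in which every edge outside $P$ has been released or lies in $\bigcup_{f\in P}\mathrm{near}(f)$.*

*(iii) The amortized time is $O(Q|R|\log^{11}m)$ per build and $O(Q\log^2m)$ per update or request.*

The case $R=\emptyset$ is trivial. The rest of this section proves the lemma for $R\ne\emptyset$.

### 4.1 The port graph

Let $G_0$ be the graph at the time of the build, and let $F$ be a maximal spanning forest of $G_0-R$. We obtain $F$ from a dynamic forest structure that is modified only at builds: reinsert the previous $R$, replay the updates since the previous build, and delete the new $R$. This fits within (iii).

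Fix an Euler tour of each tree of $F$, and one visit of the tour to each vertex. The *port graph* $H$ has one node, called a *port*, for each end of each edge of $R$. Order the ports of each tree by the chosen visits to their vertices, breaking ties arbitrarily. The edges of $H$ are of two kinds.

- *Real edges* are the edges of $R$, each joining its two ports.
- *Links* join consecutive ports of a tree. A link stands for the stretch of the tour between its ports.

So $H$ has $2|R|$ nodes and maximum degree at most 3. It is built in $O(|R|\log m)$ time by sorting.

For an edge $f$ of $G$, define its *image* $\mathrm{im}(f)$ as follows. If $f\in R$, it is $\{f\}$. If $f\in F$, it is the set of links whose stretches contain $f$. Otherwise it is empty. Then $|\mathrm{im}(f)|\le2$, and the image can be found by binary search.

Run Lemma 5 on $H$ with $\kappa=2c$ and a value $q=2^{O(c)}$ fixed below. We maintain a growing edge set $B\supseteq D$, starting from $B=D$.

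For a node set $A$, let $d(A)$ be the number of edges of $H-B$ leaving $A$. Give real edges weight $1$ and links weight $c+1$. Let $b(A)$ be the total weight of the edges of $B$, each counted once for each end it has in $A$. We say that:

- $A$ is *cheap* if $d(A)\le c$ and all edges of $H-B$ leaving $A$ are real;
- $A$ is *tiny* if it is small, connected in $H-B$, and $d(A)\le2c$.

The tiny sets containing a node $x$ can be listed in time $2^{O(c^2)}$. Grow a set from $x$, and for each undecided edge leaving it, either absorb the other end or declare the edge part of the boundary. There are fewer than $q$ absorptions and at most $2c$ declarations, so the search has at most $\binom{q+2c}{2c}$ leaves.

Let $\Gamma(x)$ be the set of real edges with an end in some currently tiny set containing $x$. The set $\{x\}$ is tiny, so $\Gamma(x)$ contains the real edge at $x$.

### 4.2 The build

**Step 1.** While a large component of $H-B$ contains a tiny cheap set $A$ with $d(A)<b(A)$, add the edges leaving $A$ to $B$.

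**Step 2.** While a small component $X$ of $H-B$ contains a cheap set $A$ with $d(A)<\min\{b(A),b(X\setminus A)\}$, choose such an $A$ with least $d(A)$ and add the edges leaving it to $B$.

In Step 2, the set $A$ is connected. Otherwise one of its components $A'$ has $d(A')<b(A')$, and $A'$ is a valid choice with smaller $d$. By symmetry $X\setminus A$ is connected too. So both steps only need to list tiny sets, first around all nodes and then around each change. They take $2^{O(c^2)}|R|$ time.

We now bound $|B|$. Initially the total value of $b$ is at most $\beta=2(c+1)|D|$. Each iteration of Step 1 lowers the total value of $b$ on large components by at least $b(A)-d(A)\ge1$. So Step 1 adds at most $c\beta$ edges, and leaves the total value of $b$ at most $(2c+1)\beta$.

Step 2 splits a component with $b(X)=w$ into two components with values $w_1,w_2\le w-1$ and $w_1+w_2\le w+2c$. We claim that $X$ ends in at most $2^{2c+1}\psi(w)$ pieces, where $\psi(w)=\max\{1,w-2c\}$.

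For $w\le2c+1$, the splitting has depth at most $w$, and the claim holds. For $w\ge2c+2$, it follows by induction from $\psi(w_1)+\psi(w_2)\le w-2c$. To check this inequality, note that the left side is at most $w_1+w_2-4c$, or $(w-1-2c)+1$, or $2$, according as two, one or none of $w_1,w_2$ exceed $2c$.

Components with $w=0$ are not split. Altogether
$$|B|\le|D|+c\beta+c\,2^{2c+1}(2c+1)\beta\le2^{O(c)}|R|/q.$$
Choose $q=2^{O(c)}$ so that $|B|\le|R|/4$. The build ends by releasing the real edges of $B$.

### 4.3 Updates and requests

To *mark* a node $x$ means to release $\Gamma(x)$. A node may be marked repeatedly.

- **Insertion of an edge.** For each end, mark one port of the tree of $F$ containing it, if that tree has a port.
- **Deletion of an edge $f$.** Declare the edges of $\mathrm{im}(f)$ deleted in Lemma 5, and add the new edges of $D$ to $B$. Then mark both ends of every edge of $\mathrm{im}(f)$ and of every new edge of $B$.
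- **Request for $f$.** Return the union of $\Gamma(x)$ over all ends $x$ of edges of $\mathrm{im}(f)$.

Every real edge of $B$ is released. Parts (i) and (iii) follow from Lemma 5 and the bounds above.

**Claim 7.** *Let $Z$ be currently tiny. If $Z$ contains a marked node, then every real edge incident with $Z$ has been released. Otherwise no edge incident with $Z$ has entered $B$ since the build, and $Z$ has been tiny throughout.*

*Proof.* Whenever an edge incident with $Z$ enters $B$ after the build, a node of $Z$ is then marked. This gives the second statement. It also shows that $Z$ was already tiny when one of its nodes was last marked, which gives the first. ∎

### 4.4 Proof of (ii)

Among all cuts $K'$ with $P\subseteq K'\subseteq P\cup R$ and $|K'|\le|K|$, choose one minimizing $|K'\setminus B|$. Write $K'=\delta_G(S)$, and put each port on the side of its vertex. Call an edge of $H$ *crossing* if its ends lie on different sides.

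Every crossing edge of $H-D$ lies in the image of an edge of $K'$. A real edge outside $D$ is still in $G$, so if it is crossing, it belongs to $K'$. The stretch of a link outside $D$ is still a walk in $G$, so if the link is crossing, the walk contains an edge of $K'$. In particular, $H-D$ has at most $2c$ crossing edges.

Suppose that some $e\in K'\setminus P$ is not released and lies in no $\mathrm{near}(f)$ with $f\in P$. Then $e$ is a crossing real edge of $H-B$. Let $X$ be its component in $H-B$, and define $Z$ as follows.

- If $X$ is small, let $Z=X$.
- If $X$ is large, remove the crossing edges from $H-B$, and let $Z$ be a small component containing an end of $e$. It exists by Lemma 5(b), since $D\subseteq B$.

In both cases $Z$ is tiny and incident with $e$. By Claim 7, $Z$ has no marked node and has been tiny since the build. Therefore $Z$ contains no end of an edge of $\mathrm{im}(f)$ for any $f\in P$, since otherwise $e\in\mathrm{near}(f)$. As $K'\setminus P\subseteq R$, it follows that
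$$\text{every crossing edge of }H-B\text{ incident with }Z\text{ is a real edge in }K'\setminus P.\tag{2}$$

Next we find $A\subseteq Z$ with $b(A)\le d(A)$. Recall that the edges of $B$ incident with $Z$ are the same as at the end of the build.

- If $X$ is large, then $Z$ is cheap by (2), and it lay in a large component at the end of the build. Step 1 had terminated, and Step 2 does not affect large components. So $A=Z$ satisfies $b(A)\le d(A)$.
- If $X$ is small, its two sides are both cheap by (2). Since Step 2 had terminated, one side $A$ satisfies $b(A)\le d(A)$.

In either case, the $d(A)$ edges of $H-B$ leaving $A$ include $e$ and lie in $K'\setminus P$. The edges of $B$ leaving $A$ have total weight at most $d(A)\le c$. So there are at most $d(A)$ of them, and all are real. None lies in $P$, because $Z$ avoids the images of $P$.

No link leaves $A$, so $A$ is the set of all ports of certain trees of $F$, each of which has a port. Let $U$ be the vertex set of these trees. They span components of $G_0-R$, so $\delta_{G_0}(U)=\delta_H(A)$. Since $A$ has no marked node, none of these edges has been deleted, and no edge has been inserted at $U$. Thus $\delta_G(U)=\delta_H(A)$.

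Now consider the cut $K'\mathbin{\triangle}\delta_G(U)$. It arises from $K'$ by removing $d(A)\ge1$ edges outside $B\cup P$ and toggling at most $d(A)$ edges of $(B\cap R)\setminus P$. This contradicts the choice of $K'$, and Lemma 6 is proved. ∎

## 5. The hierarchy: proof of Theorem 1

Let $L=\lceil\log_2m\rceil$ and $m_i=2^{L-i}$. We keep levels $0,\dots,L$ as in Lemma 6. **Every level processes only the actual updates to $G$.** After an update has been processed, the levels exchange messages in increasing order of level.

### Messages

A *message* is a set of at most $c$ edges. There are three rules.

1. When an edge $e$ is inserted into $G$, level 0 receives $\{e\}$.
2. When a level releases $e$, it sends $\{e\}$.
3. When a level receives $M$, it sends $M$. If $|M|<c$, it also requests $\mathrm{near}(f)$ for each $f\in M$, and sends $M\cup\{e\}$ for each $e\in\mathrm{near}(f)\setminus M$.

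Edges no longer in $G$ are ignored. A message sent by level $i<L$ is received by level $i+1$, unless it is sent during a build.

Let $\mathrm{Out}_i$ be the set of current edges that occur in a message sent by level $i$ since the start of its last build. Let $\mathrm{Out}_{-1}=E(G)$. Initially all levels are built on the empty set.

**Rebuilding rule.** At the end of an update, find the least $i\ge0$ with $|\mathrm{Out}_i|>m_{i+1}$, if there is one. For $j=i,\dots,L$ in order, build level $j$ on $R_j:=\mathrm{Out}_{j-1}$.

By the minimality of $i$ and Lemma 6(i), each such build has $|R_j|\le m_j$ and leaves $|\mathrm{Out}_j|\le m_j/4$. Since $m_{L+1}=1/2$, the set $\mathrm{Out}_L$ is empty between operations.

### Queries

To answer $(u,v)$, insert a new edge $g=uv$ and propagate the messages, but postpone the rebuilding rule. The cuts containing $g$ are exactly the $u$–$v$ cuts of the original graph with $g$ added.

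**Lemma 8.** *If some cut containing $g$ has at most $c$ edges, then $\mathrm{Out}_L$ contains a smallest cut containing $g$.*

*Proof.* We construct smallest cuts $K_0,\dots,K_{L+1}$ containing $g$. For $i\le L$ they satisfy:

$(I_i)$ Every edge of $K_i\setminus R_i$ lies in a message $M\subseteq K_i$ received by level $i$ since its last build.

Any smallest cut containing $g$ satisfies $(I_0)$, by rule 1.

Given $K_i$, let $P$ be the union of all messages $M\subseteq K_i$ received by level $i$ since its last build. Then $K_i\subseteq P\cup R_i$. Also $g\in P$, because $\{g\}$ has just been forwarded through all levels.

If $P=K_i$, put $K_{i+1}=K_i$. Otherwise all these messages have fewer than $c$ edges, so level $i$ requested $\mathrm{near}(f)$ for each of their edges on receiving them. Let $K_{i+1}\supseteq P$ be the cut that Lemma 6(ii) gives for these answers. It is again a smallest cut containing $g$.

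Every $e\in K_{i+1}$ lies in a message $M'\subseteq K_{i+1}$ sent by level $i$ since the start of its last build:

- if $e\in P$, take the forwarded message;
- if $e$ was released, take $\{e\}$;
- otherwise $e\in\mathrm{near}(f)$ for an edge $f$ of a received message $M\subseteq P$, and we take $M\cup\{e\}$.

Hence $K_{i+1}\subseteq\mathrm{Out}_i$. For $i=L$ this proves the lemma.

For $i<L$, the last build of level $i+1$ came after the last build of level $i$. If $M'$ was sent before the last build of level $i+1$, then $e\in R_{i+1}$. Otherwise level $i+1$ has received $M'$ since that build. This is $(I_{i+1})$. ∎

We keep one further dynamic connectivity structure for $G$. Delete $\mathrm{Out}_L$ from it, find the components containing the ends of these edges, and reinsert them. This yields the graph in which all edges outside $\mathrm{Out}_L$ are contracted, apart from isolated vertices. Its cuts are exactly the cuts of $G$ contained in $\mathrm{Out}_L$.

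If $u$ and $v$ are merged in this graph, answer $c$. Otherwise omit $g$ and run at most $c$ augmenting-path searches. By Lemma 8, these give $\min\{\lambda(u,v),c\}$ and the required cut. The cost is $O(c+\log^2m)$ per edge of $\mathrm{Out}_L$, and we charge it to the messages that level $L$ sent in this operation. Finally, apply the rebuilding rule and delete $g$ as an ordinary update.

### Running time

Consider $t$ updates, counting a query as two. We count only messages sent outside builds, since the others are never received.

By Lemma 6(i), rules 1 and 2 create at most $t+(L+1)Qt$ singletons. Every message descends from one of these by at most $c-1$ extensions under rule 3. An extension is specified by a level and one of at most $cQ$ edges. Each resulting message is forwarded through at most $L+1$ levels. So the number of sendings is at most
$$\bigl(t+(L+1)Qt\bigr)\cdot c\,\bigl((L+1)cQ\bigr)^{c-1}\cdot(L+1)\le t\cdot2^{O(c^3)}\log^{c+1}m .$$

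A rebuild triggered at level $i$ costs $O(Qm_i\log^{11}m)$ in total. Since the last build of level $i$, the set $\mathrm{Out}_i$ has gained more than $m_i/4$ edges, so level $i$ has sent more than $m_i/(4c)$ messages. Charging $O(cQ\log^{11}m)$ to each sending therefore pays for all rebuilds, as well as for the requests and queries. Processing the updates at all levels costs a further $O(tQ\log^3m)$.

The total is $t\cdot2^{O(c^3)}\log^{c+12}m$. This proves Theorem 1. ∎

## 6. Global minimum cut: proof of Theorem 2

Let $T$ be a spanning tree, and consider a multiset of vertex pairs called *demands*. A demand *covers* the edges on the $T$-path between its ends. Let $\mathrm{cov}(e)$ be the number of demands covering $e$. When the demands are the edges of $G$, this is the size of the cut defined by $T-e$.

Maintaining the minimum of $\mathrm{cov}$ is the square-root bottleneck in [T, dVC]. We remove it by deferring coverage to higher levels, as [MPY] do for bridges.

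**Lemma 9.** *Let $T$ undergo links and cuts, and let at most $m$ demands undergo insertions and deletions. The changes come in batches, and $T$ is a spanning tree after each batch. Then $\min\{k+1,\min_e\mathrm{cov}(e)\}$ can be reported after each batch, deterministically, in amortized time $O(k^4\log^5m)$ per change.*

*Proof.* A level is now built on the current tree $T_0$ and a set $R$ of demands. It *retains* each demand of $R$ until that demand is released or deleted. Each retained demand has a fixed *local part*, consisting of at most two paths. After every batch we guarantee:

$(*)$ The local part of a retained demand lies on its $T$-path. Every other edge of that path is covered by more than $k$ released, undeleted demands of $R$.

**Hubs and local parts.** Let $p=Ck^2\log m$ for a large constant $C$, and root $T_0$. Working bottom-up, make a vertex a *hub* if its subtree contains more than $p$ demand ends that are not in the subtree of an earlier hub. Add the root, and close the set of hubs under lowest common ancestors. There are $h=O(1+|R|/p)$ hubs. Each component of $T_0$ minus the hubs, called a *cell*, contains at most $p$ demand ends.

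The smallest subtree containing the hubs is the *skeleton*. It consists of the hubs and $h-1$ internally disjoint paths between them. A *group* is a hub or the nonempty interior of such a path. Let $\pi(x)$, the *projection* of $x$, be the skeleton vertex nearest to $x$.

To compute these objects, keep $T_0$ in dynamic trees that are brought up to date only at builds. Sorting the demand ends in tour order and taking common ancestors gives a compressed tree of size $O(1+|R|)$, in $O((1+|R|)\log m)$ time. The hubs and projections are computed on it. The cell of any vertex is found by a nearest-hub-ancestor query, followed by one step back towards that vertex.

A cell is *spoiled* once an edge incident with it is linked or cut. A demand is *active* while it is undeleted and neither end lies in a spoiled cell. An undeleted demand is released when it becomes inactive. Active demands may be released too, as described below.

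Let $xy$ be active. If $\pi(x)$ and $\pi(y)$ lie in the same group, every edge of its $T_0$-path is incident with the cell of $x$ or of $y$. So the path survives in $T$, and we take all of it as the local part.

Otherwise the local part consists of the paths from $x$ to $\pi(x)$ and from $y$ to $\pi(y)$. An edge of the first path cuts off a subtree inside the cell of $x$. That subtree is the same in $T$ as in $T_0$, and it contains none of $y,\pi(x),\pi(y)$. The second path is symmetric. So the $T$-path of $xy$ is the disjoint union of its local part and its *middle*, the $T$-path from $\pi(x)$ to $\pi(y)$.

**Releasing demands.** Number the groups in binary. Classify the demands between different groups by the first bit in which the two groups differ. For each class, and for each of the two values of that bit, do the following.

Call the groups with that bit value *left* and the others *right*. For each left group, list its demands in this class in the order of their left projections along the group. For each two consecutive demands in a list, create an *auxiliary edge* between their right groups. Delete it when either demand becomes inactive.

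In this auxiliary graph maintain a *certificate* [NI]: the union of $2k+2$ forests, each a maximal spanning forest of the edges not in earlier ones. A deletion costs amortized time $O(k\log^2m)$, brings at most one edge into the certificate, and removes no other edge from it. The ends of an edge outside the certificate coincide or are joined by $2k+2$ edge-disjoint certificate paths.

A *run* is a maximal interval of a list joined by undeleted auxiliary edges outside the certificate. We release the first $k+1$ and the last $k+1$ demands of every run. In particular, both demands of each certificate edge are released.

Initially there are $O(kh\log m)$ runs in total. So for large $C$, a build releases at most $(p+|R|)/8$ demands. A demand becoming inactive creates $O(1)$ new ends of runs. Hence each change causes $O(kp)$ releases. Between builds, the level takes time $O(k(p+|R|)\log^2m)$, plus $O(\log m)$ per change.

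**Proof of $(*)$.** Let $e$ lie on the middle of a retained demand $z$. Suppose that at most $k$ released, undeleted demands cover $e$.

The groups containing projections of active demands are disjoint paths of $T$. So at most one of them is split between the two sides of $T-e$. In the class of $z$, choose the bit value for which no such right group is split. The sides of $T-e$ then define a cut of the auxiliary graph.

Suppose an auxiliary edge crosses this cut. Then either one of its two demands covers $e$, or their left projections lie on different sides. The latter happens for at most one auxiliary edge. Each demand belongs to at most two auxiliary edges, so at most $2k+1$ certificate edges cross. Consequently no edge outside the certificate crosses.

Thus all demands in the run of $z$ have their right projections on one side, and the left projection of $z$ is on the other. By the order of the list, either all earlier or all later demands of the run have their left projections on the same side as that of $z$. All of them cover $e$. Since $z$ is retained, they include $k+1$ released demands. This contradiction proves $(*)$.

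**Stacking the levels.** Use the levels $i$ with $m_i\ge p$. Let $\mathrm{Out}_{-1}$ be the set of all demands, and let $\mathrm{Out}_i$ be $\mathrm{Out}_{i-1}$ minus the demands retained by level $i$. Apply the rebuilding rule of Section 5 after each batch. A build again leaves $|\mathrm{Out}_i|\le m_i/4$. After rebuilding, fewer than $p$ demands are retained by no level.

In a top tree for $T$, store on each edge the number of retained demands whose local parts contain it. A demand's contribution is removed when it stops being retained, and before any change that spoils its cell is applied. After each batch, temporarily add the full paths of the fewer than $p$ remaining demands, and read the minimum counter.

The counter of $e$ is at most $\mathrm{cov}(e)$. If it is smaller, take the highest level $i$ retaining a demand that covers $e$ but is not counted. By $(*)$, more than $k$ demands of $\mathrm{Out}_i$ cover $e$. By the choice of $i$, all of them are counted. So the counter and $\mathrm{cov}(e)$ agree after truncation at $k+1$.

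A change causes $O(kp\log m)$ releases over all levels. Each released or inserted demand enters $O(\log m)$ sets $\mathrm{Out}_i$, and pays $O(k\log^2m)$ towards rebuilding for each. The total is $O(k^4\log^5m)$ per change. ∎

We combine this lemma with the following result.

**Theorem** (de Vos and Christiansen [dVC, §§2.1–2.2]). *Let $G$ be connected, with a greedy packing of $\tau\ge1536k^3\log m$ trees. For $\mu=1,\dots,k$, contract the edges of load less than $2/\mu-1/(2\mu^2)$. Let $d_\mu$ be the minimum degree of the resulting graph, counting loops twice, or $\infty$ if one vertex remains. Then $d_\mu\ge\lambda$. If $\lambda\le k$, then $d_\lambda=\lambda$ or some packed tree crosses a minimum cut exactly once. Each $d_\mu$ can be maintained in amortized time $O(\log^2m)$ per edge update or load change.*

*Proof of Theorem 2.* Maintain a greedy packing with $\tau=\Theta(k^3\log m)$, and the values $d_\mu$. Apply Lemma 9 to each forest, with the edges of $G$ as demands. While $G$ is disconnected, answer $0$ and collect the changes into one batch.

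When $G$ is connected, the minimum of the values $d_\mu$ and the outputs of Lemma 9 equals $\min\{\lambda,k+1\}$. Each update causes $O(\tau^2)$ changes, so the amortized time is $O(\tau^2k^4\log^5m)=O(k^{10}\log^7m)$.

For the approximation we use the standard sampling reduction [T]. Let $k=C'\varepsilon^{-2}\log m$, with $\varepsilon<1$ and $C'$ a large constant. For $0\le i\le L$, let $G_i$ contain each edge independently with probability $2^{-i}$, and run the exact algorithm on $G_i$. Report $2^i\lambda(G_i)$ for the least $i$ with $\lambda(G_i)\le k$.

If $\lambda\le k$, this answer is exact. Otherwise let $j$ be least with $2^{-j}\lambda\le k/2$. Every $i\le j$ has $2^{-i}\lambda>k/4$, so Karger's sampling theorem [K] gives $\lambda(G_i)=(1\pm\varepsilon)2^{-i}\lambda$ with high probability. In particular $\lambda(G_j)\le k$. So the chosen index is at most $j$, and the answer is $(1\pm\varepsilon)\lambda$. The time is $O(k^{10}\log^8m)=O(\varepsilon^{-20}\log^{18}m)$. ∎
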